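\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assum}[theo]{Assumptions}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exa}[theo]{Example}
\numberwithin{equation}{section}

\def\mG{\mathsf{G}}
\def\mV{\mathsf{V}}
\def\mF{\mathsf{F}}
\def\me{\mathsf{e}}
\def\Efun{\mathscr{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[The discrete $p$-Laplace operator on Sierpi\'nski carpets]{Poincar\'e and Harnack inequalities for the discrete $p$-Laplace operator on Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the discrete $p$-Laplace operator on the generalized Sierpi\'nski carpet graphs in $\Z^d$, a class that contains the Menger sponge. For every $d\ge2$ and every $p\in(1,\infty)$ we prove a Poincar\'e inequality whose scaling matches that of the capacity of annuli. We deduce the scale-invariant elliptic Harnack inequality and, for $p\ge2$, the sharp decay rate of the $p$-heat semigroup. The linear case is due to Barlow and Bass; for $p\ne2$ these inequalities were known only under a low-dimensionality condition. The proof rests on averaging over a tower of almost equitable partitions.
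\end{abstract}
\maketitle

\section{Introduction}

The \emph{discrete $p$-Laplacian} of a graph with edge weights $a$,
\begin{equation}\label{eq:plap}
\Delta_pf(x):=\sum_{y\sim x}a(x,y)\,|f(x)-f(y)|^{p-2}\big(f(x)-f(y)\big),
\end{equation}
goes back to the work of Nakamura and Yamasaki on nonlinear networks~\cite{NakYam76}. Its parabolic theory was set up by Mugnolo in~\cite{Mug13}. There it is also shown that the $p$-heat flow respects the symmetries of the graph in a wide sense: averaging over the classes of an \emph{almost equitable partition} does not increase the $p$-energy $\Efun$.

Such results hold on any graph. In order to know how regular solutions are, or how fast they decay, one needs geometric information, and this usually takes the form of two estimates. Suppose that balls of radius $r$ have about $r^\alpha$ nodes. The first estimate is a Poincar\'e inequality
\begin{equation}\label{eq:introPI}
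\min_{t\in\R}\sum_{y\in B(x,r)}|f(y)-t|^p\le Cr^\beta\,\Efun_{B(x,\lambda r)}(f).
\end{equation}
The second one asks for cutoff functions that show it to be optimal:
\begin{equation}\label{eq:introcap}
\psi=1\hbox{ on }B(x,r),\qquad \psi=0\hbox{ off }B(x,2r),\qquad \Efun(\psi)\le Cr^{\alpha-\beta}.
\end{equation}
On lattices both hold with $\beta=p$. In this regime the Harnack inequality and the Liouville theorem are due to Holopainen and Soardi~\cite{HolSoa97}; for the long-time behavior of the flow see~\cite{HuaMug15,AndTed20,SurZha26}.

\bigskip
The standard test for a theory that reaches beyond the case $\beta=p$ is the family of \emph{generalized Sierpi\'nski carpets}. On these graphs $\beta$ is not known explicitly, and the difficulty is to prove~\eqref{eq:introPI} and~\eqref{eq:introcap} with the \emph{same} scaling. For $p=2$ this was achieved by Barlow and Bass, first in the plane~\cite{BarBas89} and ten years later in all dimensions~\cite{BarBas99a,BarBas99b}. In higher dimensions their proof depends on a coupling of random walks, a tool that belongs to the linear theory.

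The analytic approach of Kusuoka and Zhou~\cite{KusZho92} does extend to $p\neq2$, but so far only under restrictions on the dimension. Shimizu~\cite{Shi24} treats the case $\alpha<\beta$. Kigami~\cite{Kig23} has isolated the required matching of constants under the name of \emph{conductive homogeneity}, and verified it for planar carpets. The furthest-reaching result we are aware of is that of Murugan and Shimizu~\cite{MurShi25}, whose method yields the Poincar\'e and Harnack inequalities if
\begin{equation}\label{eq:low}
\alpha-\beta<1 .
\end{equation}
This condition fails for the Menger sponge if $p$ is close to $1$, and for any given $p$ it fails for suitable carpets of high dimension, see Example~\ref{exa:low}. The Poincar\'e inequality on generalized Sierpi\'nski carpets for $p\ne2$ is recorded as an open problem by Eriksson-Bique in~\cite[\S~1.1]{Eri26}.

In this paper we prove~\eqref{eq:introPI}, \eqref{eq:introcap} and the elliptic Harnack inequality for all carpets, in all dimensions, and for all $p\in(1,\infty)$. Even for $p=2$ this gives a short, purely analytic proof of the Harnack inequality of Barlow and Bass.

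The idea is the following. At each scale $L^k$ the local reflections of the carpet define an almost equitable partition, and hence an averaging operator $P_k$. These operators interpolate between the value of a function at a node $x$ and its global mean. The reflected copies of \emph{any} sufficiently long path issuing from $x$ form a connected network, along which $P_{k+1}f(x)-P_kf(x)$ can be estimated. If $x$ lies on a face of the carpet, then only a thin layer along that face is charged for this step, and the costs of all scales add up to a geometric series.

The article is organized as follows. Section~\ref{sec:setting} introduces the carpets and contains the main result, Theorem~\ref{thm:main}. In Section~\ref{sec:symm} we carry out the argument just sketched; Theorem~\ref{thm:key} is the new ingredient of the paper. Folding a carpet onto one of its cells is a device of Barlow and Bass, and joining the symmetric copies of a curve is one of Bourdon and Kleiner~\cite{BouKle13}, who used it to show that moduli are multiplicative. In Section~\ref{sec:poinc} we deduce~\eqref{eq:introPI} and~\eqref{eq:introcap}. Section~\ref{sec:harnack} passes from these to the Harnack inequality. There we combine De Giorgi's method with the \emph{Whitney blending} of~\cite{Eri26}, see also~\cite{Yan25}; we claim no novelty for this implication, but we include a direct proof for graphs. Section~\ref{sec:heat} deals with the $p$-heat equation. A few standard facts about $\Delta_p$ are proved in the Appendix, so that the paper is self-contained.

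\section{General setting and the energy functional}\label{sec:setting}

Fix $p\in(1,\infty)$ and integers $d\ge2$, $L\ge3$. Two points of $\Z^d$ are \emph{adjacent}, $x\sim y$, if their Euclidean distance is $1$, and subsets of $\Z^d$ are regarded as induced subgraphs.

\begin{assum}\label{standing}
The pattern $\mV_1\subset\{0,\dots,L-1\}^d$ satisfies the following conditions.
\begin{itemize}
\item It is invariant under all isometries of the cube $\{0,\dots,L-1\}^d$.
\item It is connected.
\item It contains $\{0,\dots,L-1\}\times\{0\}^{d-1}$.
\end{itemize}
\end{assum}

These are the conditions of~\cite{BarBas99a}, except that we do not need their non-diagonality assumption. We put
\[
\mV_0:=\{0\},\qquad \mV_{n+1}:=\mV_n+L^n\mV_1,\qquad \mV:=\bigcup_{n\ge0}\mV_n ,
\]
and call the graph $\mG$ with node set $\mV$ a \emph{generalized Sierpi\'nski carpet}. Thus $\mV$ consists of the points all of whose base-$L$ digits lie in $\mV_1$. In particular $\mV_{k+m}=\mV_k+L^k\mV_m$, and $\mV_k$ is invariant under the isometries of $\{0,\dots,L^k-1\}^d$. We write
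\[
N:=|\mV_1|,\qquad \alpha:=\frac{\log N}{\log L}.
\]
The sets $Q_k(z):=\mV_k+L^kz$, $z\in\mV$, are the \emph{$k$-cells}. They partition $\mV$, and $Q_k(z)$, $Q_k(z')$ are joined by an edge if and only if $z\sim z'$; in this case we call them adjacent. The graph distance of $\mG$ is denoted by $\dist$, and $B(x,r):=\{y:\dist(x,y)\le r\}$.

The edges carry weights $a$ with $\Lambda^{-1}\le a\le\Lambda$. No symmetry is required of $a$. Unless we indicate otherwise, $C$ and $c$ denote positive constants that depend only on $d,L,\mV_1,p,\Lambda$.

\begin{lemma}\label{lem:geom}
Each $k$-cell is connected and has diameter at most $\kappa L^k$, where $\kappa:=Nd$. Furthermore,
\begin{equation}\label{eq:vol}
c(1+r)^\alpha\le|B(x,r)|\le C(1+r)^\alpha\qquad\hbox{for all }x\in\mV,\ r\ge0.
\end{equation}
\end{lemma}

\begin{proof}
By the Assumptions~\ref{standing}, every cell contains the one-dimensional edges of its cube. Let $D_k$ be the largest distance in $\mV_k$ from the corner $0$. From any node we can walk to a corner of its $(k-1)$-cell, and then along the edges of at most $N$ such cells to $0$. Hence $D_k\le D_{k-1}+NdL^{k-1}$, and $2D_k\le\kappa L^k$. Now~\eqref{eq:vol} follows, because $B(x,\kappa L^k)$ contains a $k$-cell whereas $B(x,L^k)$ meets at most $3^d$ of them.
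\end{proof}

Orient the edges arbitrarily and let $\nabla f(\me)$ be the difference of the values of $f$ at the endpoints of $\me$. For $U\subset\mV$ we consider the energy
\[
\Efun_U(f):=\sum_{\me\subset U}a(\me)|\nabla f(\me)|^p,\qquad \Efun:=\Efun_\mV ,
\]
where the sum runs over the edges with both endpoints in $U$. A function $u$ is \emph{harmonic} (resp., \emph{subharmonic}, \emph{superharmonic}) in $U$ if $\Delta_pu=0$ (resp., $\le0$, $\ge0$) on $U$, with $\Delta_p$ as in~\eqref{eq:plap}. The mean of $f$ over a finite set $U$ is denoted by $f_U$.

\begin{defi}
For $n\ge1$ let $\mF_n^-:=\{x\in\mV_n:x_1=0\}$ and $\mF_n^+:=\{x\in\mV_n:x_1=L^n-1\}$. A \emph{crossing} of $\mV_n$ is a self-avoiding path in $\mV_n$ from $\mF_n^-$ to $\mF_n^+$. The \emph{conductance} of $\mV_n$ is
\[
c_n:=\min\Big\{\sum_{\me\subset\mV_n}|\nabla f(\me)|^p:\ f=0\hbox{ on }\mF_n^-,\ f=1\hbox{ on }\mF_n^+\Big\}.
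\]
The minimizer, which is unique by strict convexity and takes values in $[0,1]$, is denoted by $h_n$. We also set $c_0:=1$.
\end{defi}

Here is our main result.

\begin{theo}\label{thm:main}
Let $\mG$ be a generalized Sierpi\'nski carpet and $p\in(1,\infty)$. There are $\beta\ge p$ and $\lambda\ge2$, independent of $a$, for which the following assertions hold.
\begin{enumerate}[(1)]
\item $cL^{n(\alpha-\beta)}\le c_n\le CL^{n(\alpha-\beta)}$ for all $n\ge0$.
\item For all $x\in\mV$ and $r\ge0$ there is $\psi:\mV\to[0,1]$ with $\psi=1$ on $B(x,r)$, $\psi=0$ off $B(x,2r)$, and $\Efun(\psi)\le C(1+r)^{\alpha-\beta}$.
\item For all $f:\mV\to\R$, all $n$-cells $Q$, all $x\in\mV$ and all $r\ge1$,
\[
\sum_{y\in Q}|f(y)-f_Q|^p\le CL^{n\beta}\Efun_Q(f),\qquad
\min_{t\in\R}\sum_{y\in B(x,r)}|f(y)-t|^p\le Cr^\beta\Efun_{B(x,\lambda r)}(f).
\]
\item If $u:\mV\to[0,\infty)$ is harmonic in $B(x,2r)$, then
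\[
\max_{B(x,r)}u\le C\min_{B(x,r)}u .
\]
\end{enumerate}
\end{theo}

Applying (4) to $u-\inf u$ and letting $r\to\infty$, one finds that every harmonic function on $\mV$ that is bounded from below is constant.

\begin{exa}\label{exa:low}
Suppose that $\mV_1$ contains $M$ full columns parallel to the first axis. Then $\mV_n$ contains $M^n$ of them, so that $c_n\ge M^nL^{n(1-p)}$. By (1), condition~\eqref{eq:low} therefore fails whenever $p\le\log M/\log L$. The Menger sponge has $L=3$ and $M=4$. The $d$-dimensional carpet obtained by removing only the central cube has $L=3$ and $M=3^{d-1}-1$, and~\eqref{eq:low} fails for all $p$ up to almost $d-1$.
\end{exa}

Before turning to the proof we record how conductances are bounded from above. For $f:\mV_n\to\R$ let
\[
|Df|(x):=\sum_{y\in\mV_n,\ y\sim x}|f(x)-f(y)|.
\]
Then $\||Df|\|_{\ell^p}^p\le C\Efun_{\mV_n}(f)$, and
\begin{equation}\label{eq:osc}
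\max_Uf-\min_Uf\le\sum_{x\in U}|Df|(x)\qquad\hbox{for every connected }U\subset\mV_n .
\end{equation}

\begin{lemma}\label{lem:dual}
Let $n\ge1$, $\ell\ge0$ and $\omega:\mV_n\to[0,\infty)$. If $\sum_{y\in\gamma}\omega(y)\ge\ell$ for every crossing $\gamma$, then $\ell^pc_n\le C\|\omega\|_{\ell^p}^p$.
\end{lemma}

\begin{proof}
Let $\ell>0$. Put $\varphi:=0$ on $\mF_n^-$. For $x\notin\mF_n^-$ let $\varphi(x)$ be the minimum of $\sum_{y\in\gamma}\omega(y)$ over the paths $\gamma$ from $\mF_n^-$ to $x$. Then $|\varphi(x)-\varphi(y)|\le\omega(x)+\omega(y)$ for $x\sim y$, and $\min\{\varphi/\ell,1\}$ is admissible in the definition of $c_n$.
\end{proof}

\section{Symmetries}\label{sec:symm}

Let $W_k$ be the group of automorphisms of $\Z^d$ generated by the permutations of the coordinates, the reflections $x_i\mapsto-1-x_i$, and the translations by vectors in $L^k\Z^d$. Then $W_{k+1}\subset W_k$, and $W_0$ is transitive. The stabilizer $S_k\subset W_k$ of the cube $\{0,\dots,L^k-1\}^d$ has $2^dd!$ elements. It is generated by the transpositions $(1\,j)$ of coordinates together with $x_1\mapsto L^k-1-x_1$, and every element of $W_k$ is an element of $S_k$ followed by a translation. Hence $W_k$ leaves the periodic set $\mV_k+L^k\Z^d$ invariant, although it does not preserve $\mV$.

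We also use the \emph{folding map} $\pi_k:\Z^d\to\{0,\dots,L^k-1\}^d$. It acts on each coordinate by the $2L^k$-periodic function which equals $t$ for $0\le t<L^k$ and $2L^k-1-t$ for $L^k\le t<2L^k$. It satisfies $\pi_k(x)\in W_kx$, it maps $\mV$ onto $\mV_k$, and it sends adjacent points to adjacent or equal points.

\begin{defi}
Fix $n\ge1$. For $0\le k\le n$ and $x\in\mV_n$ let
\[
O_k(x):=W_kx\cap\mV_n=S_k\pi_k(x)+L^k\mV_{n-k}.
\]
The \emph{orbitwise averaging operator} is defined by $P_kf(x):=f_{O_k(x)}$ for $f:\mV_n\to\R$.
\end{defi}

The set $O_k(x)$ meets each of the $N^{n-k}$ $k$-cells of $\mV_n$ in the same number of points, and this number is at most $2^dd!$. The operator $P_k$ is a contraction on $\ell^p(\mV_n)$ by Jensen's inequality, the function $P_kf$ is the same on all $k$-cells up to translation, and $P_0f$ is the constant $f_{\mV_n}$.

\begin{rem}
An edge between two different $k$-cells joins a node to its mirror image, and so it stays inside one class $O_k(x)$. Consequently, for $a\equiv1$ these classes form an almost equitable partition of $\mV_n$, and $P_k$ is the cellwise averaging operator of~\cite[\S~4]{Mug13}. In general this partition is not equitable, and it does not come from automorphisms of $\mV_n$.
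\end{rem}

\begin{lemma}\label{lem:network}
Let $k\ge0$, and let $\gamma$ be a path in $\mV$ whose first coordinate starts at $0$, ends at $L^k-1$, and stays between these values. If $Z\subset\mV$ is connected, then so is
\[
W_k\gamma\cap\bigcup_{z\in Z}Q_k(z).
\]
\end{lemma}

\begin{proof}
Let $\bar\gamma:=\pi_k(\gamma)$ and $\Gamma:=S_k\bar\gamma\subset\mV_k$. The set in question is $\Gamma+L^kZ$. Folding does not affect the first coordinate of $\gamma$. Thus $\bar\gamma$ is a path in $\mV_k$, possibly with repeated nodes, from $\{x_1=0\}$ to $\{x_1=L^k-1\}$.

We claim that $s\bar\gamma$ meets $\bar\gamma$ for each of the generators $s$ of $S_k$ listed above. The difference $x_1-x_j$ is nonpositive at the beginning of $\bar\gamma$, nonnegative at its end, and changes by at most $1$ in each step. Hence $\bar\gamma$ contains a fixed point of $(1\,j)$. If $L^k$ is odd, then $\bar\gamma$ also contains a fixed point of $x_1\mapsto L^k-1-x_1$. If $L^k$ is even, then it contains an edge whose endpoints are exchanged by this reflection. This proves the claim.

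It follows that $s_1\cdots s_i\bar\gamma$ meets $s_1\cdots s_{i+1}\bar\gamma$ for any sequence of generators, so $\Gamma$ is connected. For each $j$ it contains a point with $x_j=L^k-1$, as well as the mirror image of this point with $x_j=0$. Therefore $\Gamma+L^kz$ and $\Gamma+L^kz'$ are joined by an edge whenever $z\sim z'$.
\end{proof}

The next estimate is the core of the paper. It shows that a function which vanishes on one face cannot have mean $1$ at a much lower cost than that of reaching the value $1$ on the whole opposite face.

\begin{theo}\label{thm:key}
For all $n\ge1$ and all $f:\mV_n\to\R$,
\[
c_n\,|f_{\mV_n}|^p\le C\Big(\Efun_{\mV_n}(f)+\sum_{x\in\mF_n^-}|f(x)|^p\Big).
\]
\end{theo}

\begin{proof}
Let $g:=|Df|$ and $T_k:=\{y\in\mV_n:y_1<L^k\}$. We are going to apply Lemma~\ref{lem:dual} to the weight
\[
\omega:=|f|\,{\bf 1}_{\mF_n^-}+2^dd!\,N\sum_{k=0}^n{\bf 1}_{T_k}P_kg .
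\]

Let $\gamma$ be a crossing of $\mV_n$ with first node $x$. For $0\le k\le n$ let $\gamma_k$ be the initial segment of $\gamma$ that ends at the first node with first coordinate $L^k-1$. Then $\gamma_k\subset T_k$. The set $\Gamma_k:=W_k\gamma_k\cap\mV_n$ is the union of the classes $O_k(y)$, $y\in\gamma_k$, whence
\begin{equation}\label{eq:count}
\sum_{z\in\Gamma_k}g(z)\le\sum_{y\in\gamma_k}|O_k(y)|\,P_kg(y)\le2^dd!\,N^{n-k}\sum_{y\in\gamma_k}P_kg(y).
\end{equation}

By Lemma~\ref{lem:network}, $\Gamma_n$ is connected. It contains $O_n(x)$, so that~\eqref{eq:osc} and~\eqref{eq:count} yield
\begin{equation}\label{eq:top}
|f(x)-P_nf(x)|\le2^dd!\sum_{y\in\gamma_n}P_ng(y).
\end{equation}
Now let $k<n$, and let $Q$ be one of the $N^{n-k-1}$ $(k+1)$-cells of $\mV_n$. Since $\mV_1$ is connected, so is $\Gamma_k\cap Q$, again by Lemma~\ref{lem:network}. This set contains $O_k(x)\cap Q$ and hence also $O_{k+1}(x)\cap Q$. By~\eqref{eq:osc},
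\[
\big|f_{O_{k+1}(x)\cap Q}-f_{O_k(x)\cap Q}\big|\le\sum_{z\in\Gamma_k\cap Q}g(z).
\]
Each of $O_k(x)$ and $O_{k+1}(x)$ is equidistributed among the cells $Q$. Averaging over $Q$ and using~\eqref{eq:count} we thus obtain
\begin{equation}\label{eq:step}
|P_{k+1}f(x)-P_kf(x)|\le N^{k+1-n}\sum_{z\in\Gamma_k}g(z)\le2^dd!\,N\sum_{y\in\gamma_k}P_kg(y).
\end{equation}
Because $P_0f(x)=f_{\mV_n}$, adding~\eqref{eq:top} and~\eqref{eq:step} for $k=0,\dots,n-1$ gives
\[
|f_{\mV_n}|\le\sum_{y\in\gamma}\omega(y).
\]

It remains to estimate $\omega$. The layer $T_k$ consists of $|\mF_1^-|^{n-k}$ $k$-cells, and $|\mF_1^-|\le N/2$ because $\mF_1^-$ and $\mF_1^+$ are disjoint and of equal size. Since $P_kg$ is the same on all $k$-cells,
\[
\|{\bf 1}_{T_k}P_kg\|_{\ell^p}^p\le2^{k-n}\|P_kg\|_{\ell^p}^p\le2^{k-n}\|g\|_{\ell^p}^p\le C\,2^{k-n}\Efun_{\mV_n}(f).
\]
The series $\sum_{k\le n}2^{(k-n)/p}$ is bounded independently of $n$. The assertion now follows from Minkowski's inequality and Lemma~\ref{lem:dual}.
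\end{proof}

\begin{cor}\label{cor:disp}
If $k\ge0$ and $Q,Q'$ are adjacent $k$-cells, then
\[
c_k|f_Q-f_{Q'}|^p\le C\Efun_{Q\cup Q'}(f)\qquad\hbox{for all }f:Q\cup Q'\to\R .
\]
\end{cor}

\begin{proof}
This is clear for $k=0$. For $k\ge1$ we may use an element of $W_k$ to assume that $Q=\mV_k$ and $Q'=RQ$, where $R$ is the reflection $x_1\mapsto-1-x_1$; this changes the energies at most by a constant factor. Apply Theorem~\ref{thm:key} to $f-f\circ R$ on $\mV_k$. Its values on $\mF_k^-$ are the differences of $f$ along the edges between $Q$ and $Q'$.
\end{proof}

\section{Conductances and the Poincar\'e inequality}\label{sec:poinc}

The \emph{block} of a cell $Q_k(z)$ is the union of the cells $Q_k(z')$ with $\max_i|z_i'-z_i|\le1$.

\begin{lemma}\label{lem:cutoff}
For $k\ge1$ and $z\in\mV$ there is $\psi_z:\mV\to[0,1]$ which equals $1$ on $Q_k(z)$, vanishes outside the block of $Q_k(z)$, has zero gradient on all edges between different $k$-cells, and satisfies $\Efun(\psi_z)\le Cc_k$.
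\end{lemma}

\begin{proof}
Let $h^i$ be $h_k$ composed with the transposition $(1\,i)$. By uniqueness of the minimizer, $h^i$ is invariant under the reflection of $\mV_k$ in each coordinate $j\ne i$. For $x=\bar x+L^kz'$ with $\bar x\in\mV_k$ put
\[
\chi_i(x):=\begin{cases}
h^i(\bar x)&\hbox{if }z_i'=z_i-1,\\
1&\hbox{if }z_i'=z_i,\\
1-h^i(\bar x)&\hbox{if }z_i'=z_i+1,\\
0&\hbox{otherwise}.
\end{cases}
\]
Then $\chi_i$ has zero gradient on the edges between different $k$-cells. In direction $i$ this is due to the boundary values of $h^i$, and in the other directions to its symmetry. Its energy on each cell is at most $\Lambda c_k$. Take $\psi_z:=\min_i\chi_i$.
\end{proof}

\begin{lemma}\label{lem:mult}
One has $c\,c_kc_m\le c_{k+m}\le C\,c_kc_m$ for all $k,m\ge1$.
\end{lemma}

\begin{proof}
We begin with the upper bound, which follows the argument of~\cite{BouKle13}. Using $h_k$ on each cell of the first layer and the constant $1$ elsewhere, one sees that $c_{k+1}\le Nc_k$. So let $m\ge2$, and define on $\mV_{k+m}$
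\[
\omega:=\sum_{z\in\mV_m}|Dh_m|(z)\,|D\psi_z| .
\]
Let $\gamma$ be a crossing of $\mV_{k+m}$, and let $Z$ be the set of those $z$ for which $\gamma$ visits $Q_k(z)$. The set $Z$ is connected and meets both $\mF_m^-$ and $\mF_m^+$, so $\sum_{z\in Z}|Dh_m|(z)\ge1$ by~\eqref{eq:osc}. For each $z\in Z$ the path $\gamma$ also leaves the block of $Q_k(z)$, because $L^m>3$. Hence $\sum_{y\in\gamma}|D\psi_z|(y)\ge1$, and altogether $\sum_{y\in\gamma}\omega(y)\ge1$. At each node at most $3^d$ terms of $\omega$ are nonzero, so $\|\omega\|_{\ell^p}^p\le Cc_mc_k$. Now apply Lemma~\ref{lem:dual}.

For the lower bound let $h:=h_{k+m}$, and let $u(z)$ be the mean of $h$ on $Q_k(z)$, $z\in\mV_m$. By Corollary~\ref{cor:disp}, $\Efun_{\mV_m}(u)\le Cc_{k+m}/c_k$. Theorem~\ref{thm:key}, applied to $h$ on the cells along $\mF_{k+m}^-$ and after a reflection to $1-h$ on the cells along $\mF_{k+m}^+$, gives
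\[
\sum_{z\in\mF_m^-}|u(z)|^p+\sum_{z\in\mF_m^+}|1-u(z)|^p\le Cc_{k+m}/c_k .
\]
Redefining $u$ to be $0$ on $\mF_m^-$ and $1$ on $\mF_m^+$, we conclude that $c_m\le Cc_{k+m}/c_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.(1)--(3)]
(1) By Lemma~\ref{lem:mult}, the sequence $\log(Cc_n)$ is subadditive and $\log(c\,c_n)$ is superadditive. Fekete's lemma shows that $\lim c_n^{1/n}$ exists in $(0,\infty)$ and that $c_n$ is comparable with its $n$-th power. We define $\beta$ by writing this limit as $L^{\alpha-\beta}$. The test function $x_1/(L^n-1)$ gives $c_n\le N^n(L^n-1)^{-p}$, hence $\beta\ge p$.

(2) Let $b:=3^d(\kappa+1)$. If $r<bL$, take the indicator function of $B(x,r)$. Otherwise choose $k\ge1$ with $bL^k\le r<bL^{k+1}$. The ball $B(x,r)$ meets at most $C$ cells $Q_k(z)$. For each of them, set $\psi_z$ equal to zero outside the connected component of the block that contains $Q_k(z)$. This does not increase the energy, since $\psi_z$ vanishes at both ends of every edge that leaves the block. The component has diameter at most $bL^k\le r$ by Lemma~\ref{lem:geom}, so it lies in $B(x,2r)$. The maximum of the resulting functions has energy at most $Cc_k\le Cr^{\alpha-\beta}$.

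(3) Let $M_kf$ be the function that equals $f_{Q'}$ on each $k$-cell $Q'$. Any two $k$-cells in a $(k+1)$-cell $Q''$ are joined by a chain of at most $N$ adjacent $k$-cells in $Q''$. By Corollary~\ref{cor:disp} and (1),
\[
\sum_{y\in Q''}|M_kf(y)-M_{k+1}f(y)|^p\le CN^{k+1}c_k^{-1}\Efun_{Q''}(f)\le CL^{k\beta}\Efun_{Q''}(f).
\]
If $Q$ is an $n$-cell, then $M_0f=f$ and $M_nf=f_Q$ on $Q$, so that
\[
\|f-f_Q\|_{\ell^p(Q)}\le C\sum_{k<n}L^{k\beta/p}\Efun_Q(f)^{1/p}\le CL^{n\beta/p}\Efun_Q(f)^{1/p}.
\]
Given $r\ge1$, let $n$ be minimal with $L^n\ge r$. The union $U$ of the $n$-cells that meet $B(x,r)$ is connected, consists of at most $3^d$ cells, and lies in $B(x,\lambda r)$ for $\lambda:=1+\kappa L$. By Corollary~\ref{cor:disp}, any two of these cells satisfy $N^n|f_Q-f_{Q'}|^p\le CL^{n\beta}\Efun_U(f)$. Together with the inequality on each cell, this yields the inequality on $B(x,r)$.
\end{proof}

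\begin{rem}
Corollary~\ref{cor:disp} and Lemma~\ref{lem:cutoff} say that the product of the neighbor disparity constant and the conductance constant is bounded uniformly in the level. In the present notation, this is the property which Kigami calls $p$-conductive homogeneity, and from which the constructions of Sobolev spaces on the limiting fractal in~\cite{Kig23} start. We do not pursue the passage to the limit here.
\end{rem}

\section{The Harnack inequality}\label{sec:harnack}

From now on we use only~\eqref{eq:vol} and Theorem~\ref{thm:main}.(2)--(3).

A number $m$ is a \emph{median} of $f$ on a finite set $U$ if each of $\{f\ge m\}$ and $\{f\le m\}$ contains at least half of $U$. If $\Phi$ is monotone, then $\Phi(m)$ is a median of $\Phi\circ f$. Moreover, $|m-t|^p|U|\le2\sum_{y\in U}|f(y)-t|^p$ for all $t\in\R$. The Poincar\'e inequality therefore implies the following.

\begin{lemma}\label{lem:median}
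Let $r\ge1$ and $K>0$, and let $U,U'\subset B(x,r)$ have at least $r^\alpha/K$ elements each. If $m,m'$ are medians of $f$ on $U,U'$, then
\[
|m-m'|^p\le CKr^{\beta-\alpha}\Efun_{B(x,\lambda r)}(f).
\]
\end{lemma}

We fix $\varepsilon:=1/(40\lambda)$. The competitor in the next proof is a discrete version of the one in~\cite{Eri26}.

\begin{lemma}\label{lem:hole}
There is $\tau\in(0,1)$ with the following property. Let $\sigma\ge1$, $s:=\sigma/\varepsilon$ and $R\ge2s$. Let $v\ge0$ be subharmonic in $B(x,R)$, and suppose that $0$ is a median of $v$ on $B(y,\sigma)$ for every $y\in B(x,R)$. Then
\[
\Efun_{B(x,R-2s)}(v)\le\tau\,\Efun_{B(x,R+s)}(v).
\]
\end{lemma}

\begin{proof}
Put $\rho(y):=\min\{\sigma,\varepsilon(R-\dist(x,y))_+\}$ and $\bar\rho:=1+\rho$. Both functions are $\varepsilon$-Lipschitz. Let $I\subset\mV$ be a maximal set such that $\dist(y,y')>\min\{\rho(y),\rho(y')\}$ for distinct $y,y'\in I$. Then the balls $B(y,\rho(y))$, $y\in I$, cover $\mV$.

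Let $B_y^*:=B(y,8\lambda\bar\rho(y))$. If $z\in B_y^*$, then $|\bar\rho(y)-\bar\rho(z)|\le\bar\rho(y)/5$. Hence the points $y\in I$ with $z\in B_y^*$ lie in $B(z,10\lambda\bar\rho(z))$ and have mutual distances at least $\bar\rho(z)/3$. By~\eqref{eq:vol}, the balls $B_y^*$ have overlap at most $C$.

For $y\in I$ let $\psi_y$ be the cutoff function of Theorem~\ref{thm:main}.(2) for $B(y,\rho(y))$. Let $m_y\ge0$ be a median of $v$ on this ball, where we choose $m_y=0$ if $\rho(y)=\sigma$. Define
\[
w:=\frac{\sum_{y\in I}m_y\psi_y}{\sum_{y\in I}\psi_y};
\]
the denominator is at least $1$. Observe that $\psi_y(z)\ne0$ implies $\dist(y,z)\le2\rho(y)$. If $z\notin B(x,R)$, this forces $y=z$, so that $w(z)=v(z)$. If $z\in B(x,R-3s/2)$, it forces $\rho(y)=\sigma$, so that $w(z)=0$.

For an edge $\me$ let $I_\me$ consist of those $y\in I$ for which $\psi_y$ is nonzero at an endpoint of $\me$. Then $|I_\me|\le C$. For $y,y'\in I_\me$ the ratio $\bar\rho(y')/\bar\rho(y)$ lies in $[\frac23,\frac32]$, and $B(y',\rho(y'))\subset B(y,8\bar\rho(y))$. Lemma~\ref{lem:median} thus gives
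\begin{align*}
|\nabla w(\me)|^p&\le C\sum_{y\in I_\me}\max_{y'\in I_\me}|m_y-m_{y'}|^p\,|\nabla\psi_y(\me)|^p\\
&\le C\sum_{y\in I_\me}\bar\rho(y)^{\beta-\alpha}\Efun_{B_y^*}(v)\,|\nabla\psi_y(\me)|^p .
\end{align*}
Let $\mathsf{E}'$ be the set of edges that meet $B(x,R)$ but are not contained in $B(x,R-3s/2)$. If $\me\in\mathsf{E}'$ and $y\in I_\me$, then $\me$ and $B_y^*$ lie in $A:=B(x,R+s)\setminus B(x,R-2s)$, because $\bar\rho\le2\sigma$ and $s=40\lambda\sigma$. Since $\Efun(\psi_y)\le C\bar\rho(y)^{\alpha-\beta}$, the bounded overlap yields
\[
\sum_{\me\in\mathsf{E}'}a(\me)|\nabla w(\me)|^p\le C\Efun_A(v).
\]

Finally, we compare $v$ with $\min\{v,w\}$ by means of Lemma~\ref{lem:app}.(2). The latter function vanishes on $B(x,R-3s/2)$, and its gradient is bounded by $\max\{|\nabla v|,|\nabla w|\}$. Therefore
\[
\Efun_{B(x,R-2s)}(v)\le C\Efun_A(v)\le C\big(\Efun_{B(x,R+s)}(v)-\Efun_{B(x,R-2s)}(v)\big),
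\]
and we can take $\tau:=C/(1+C)$.
\end{proof}

\begin{lemma}\label{lem:DG}
For every $\eta>0$ there is $\delta_\eta\in(0,\frac12]$ with the following property. Let $0<\delta\le\delta_\eta$ and $r\ge1/\delta$. Let $u$ be subharmonic in $B(x,4r)$ with $u\le1$ on $B(x,5r)$. If $u$ has a nonpositive median on $B(y,\delta r)$ for every $y\in B(x,2r)$, then $u\le\eta$ on $B(x,r)$.
\end{lemma}

\begin{proof}
Put $\sigma_j:=2^{-j}\delta r$, $s_j:=\sigma_j/\varepsilon$, $n_j:=\lceil(2^j/\delta)^{1/2}\rceil$, and
\[
R_0:=2r,\qquad R_{j+1}:=R_j-(3n_j+1)s_j .
\]
Since $\sum_j(3n_j+1)s_j\le C\delta^{1/2}r$, we have $R_j\ge r$ for all $j$ if $\delta$ is small. Let $J$ be the first index with $\sigma_J<1$. We construct numbers $0=k_0\le\dots\le k_J$ such that $u$ has a median not exceeding $k_j$ on $B(y,\sigma_j)$ for every $y\in B(x,R_j)$.

Suppose that $j<J$ and $k_j$ has been found. The function $v:=(u-k_j)_+$ is subharmonic in $B(x,4r)$, and $1\le2-v\le2$ on $B(x,5r)$. Lemma~\ref{lem:app}.(3), applied to $2-v$ and to the cutoff function for $B(x,2r)$, gives $\Efun_{B(x,2r)}(v)\le Cr^{\alpha-\beta}$. Using Lemma~\ref{lem:hole} $n_j$ times we obtain
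\[
\Efun_{B(x,R_j-3n_js_j)}(v)\le C\tau^{n_j}r^{\alpha-\beta}.
\]
Let $y\in B(x,R_{j+1})$. Then $B(y,\lambda\sigma_j)$ lies in the ball on the left-hand side, and $0$ is a median of $v$ on $B(y,\sigma_j)$. By Lemma~\ref{lem:median}, every median $m$ of $v$ on $B(y,\sigma_{j+1})$ satisfies
\[
m^p\le C(\sigma_j/r)^{\beta-\alpha}\tau^{n_j}\le C(2^j/\delta)^\alpha\tau^{n_j}=:b_j^p .
\]
So we may put $k_{j+1}:=k_j+b_j$.

The balls $B(y,\sigma_J)$ are singletons, hence $u\le k_J\le\sum_{j\ge0}b_j$ on $B(x,r)$. This sum tends to $0$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.(4)]
After adding an arbitrarily small constant we may assume $u>0$. Write $\mu(y,r):=\min_{B(y,r)}u$, and call $(y,r)$ \emph{admissible} if $u$ is harmonic in $B(y,6\lambda r)$.

Let $(y,r)$ be admissible, $\delta\le\delta_{1/2}$ and $r\ge1/\delta$. By Lemma~\ref{lem:app}.(3),
\[
\Efun_{B(y,3\lambda r)}(\log u)\le Cr^{\alpha-\beta}.
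\]
Let $m$ be a median of $u$ on $B(y,\delta r)$. Lemma~\ref{lem:median}, applied to $\log u$, yields $K=K(\delta)$ such that all medians of $u$ on the balls $B(z,\delta r)$, $z\in B(y,2r)$, lie in $[m/K,Km]$. Lemma~\ref{lem:DG}, applied to $1-Ku/m$, then shows that
\begin{equation}\label{eq:weak}
m\le2K\mu(y,r).
\end{equation}

We draw two conclusions. First take $\delta=\delta_{1/2}$. Since $\mu(y,r/2)\le\mu(y,\delta r)\le m$, there is a constant $\nu>0$ with
\begin{equation}\label{eq:doubling}
\mu(y,r/2)\le2^\nu\mu(y,r).
\end{equation}
Next let $\eta:=2^{-\nu-1}$ and $\delta:=\min\{\delta_\eta,\delta_{1/2}\}$. Applying Lemma~\ref{lem:DG} to $(u-Km)/\max_{B(y,5r)}u$ and using~\eqref{eq:weak}, we find
\begin{equation}\label{eq:sup}
u(y)\le C\mu(y,r)+\eta\max_{B(y,5r)}u .
\end{equation}
For $r<1/\delta$ the inequalities~\eqref{eq:doubling} and~\eqref{eq:sup} follow from Lemma~\ref{lem:app}.(1), provided $\nu$ and then $C$ are chosen large enough. Thus they hold for all admissible pairs.

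Now let $R\ge1$ and suppose that $u$ is harmonic in $B(x_0,13\lambda R)$. Put $t(z):=1+R-\dist(x_0,z)$, let $y$ maximize $t^\nu u$ on $B(x_0,R)$, and let $r:=t(y)/10$. The ball $B(y,5r)$ lies in $B(x_0,R)$, and on it $t\ge t(y)/2$, so that $u\le2^\nu u(y)$. Hence~\eqref{eq:sup} gives $u(y)\le C\mu(y,r)$. Iterating~\eqref{eq:doubling} until the radius lies in $[R,2R)$, we get $\mu(y,r)\le(2R/r)^\nu u(x_0)$. Consequently $t(y)^\nu u(y)\le CR^\nu u(x_0)$, and by the choice of $y$,
\begin{equation}\label{eq:almost}
u\le Cu(x_0)\qquad\hbox{on }B(x_0,R/2).
\end{equation}

Finally, let $u$ be harmonic in $B(x,2r)$. Any two nodes of $B(x,r)$ are joined within this ball by a path of length at most $2r$. If $r\ge26\lambda$, we apply~\eqref{eq:almost} with $R=r/(13\lambda)$ a bounded number of times along this path. If $r<26\lambda$, we use Lemma~\ref{lem:app}.(1) instead.
\end{proof}

\begin{rem}
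Because the weights are arbitrary, the Harnack inequality extends to the equations $\sum_{y\sim x}A_{\{x,y\}}(u(x)-u(y))=0$, where the $A_\me$ are odd functions with $\Lambda^{-1}|t|^p\le tA_\me(t)\le\Lambda|t|^p$. Indeed, each solution is harmonic with respect to suitable weights $a$ with values in $[\Lambda^{-1},\Lambda]$.
\end{rem}

\section{The $p$-heat equation}\label{sec:heat}

In this section $p\ge2$, and we study the Cauchy problem
\begin{equation}\tag{HE$_p$}
\dot\varphi(t)=-\Delta_p\varphi(t),\quad t\ge0,\qquad\varphi(0)=f\in\ell^1(\mV).
\end{equation}
The operator $\Delta_p$ is Lipschitz continuous on bounded subsets of $\ell^1(\mV)$, so there is a unique local solution of class $C^1$. For $k>0$ the function $v:=(\varphi-k)_+$ is supported in a fixed finite set on each compact time interval, and summation by parts gives
\begin{equation}\label{eq:dissip}
\frac{d}{dt}\|v\|_{\ell^1}\le0,\qquad\frac{d}{dt}\|v\|_{\ell^2}^2\le-2\Efun(v)\qquad\hbox{for a.e. }t.
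\end{equation}
The same holds for $-\varphi$. Letting $k\to0$ we see that $\|\varphi(t)\|_{\ell^1}$ does not increase, so the solution is global. It is the orbit $e^{-t\Delta_p}f$ of the semigroup of~\cite{Mug13}, with unit node weights.

\begin{theo}\label{thm:heat}
Let $p\ge2$ and $\theta:=\alpha(p-2)+\beta$. Then
\[
\|e^{-t\Delta_p}f\|_{\ell^\infty}\le C\,t^{-\alpha/\theta}\|f\|_{\ell^1}^{\beta/\theta}\qquad\hbox{for all }t>0,\ f\in\ell^1(\mV).
\]
The rate is optimal: for every $t\ge1$ there is $f\ge0$ with $\|f\|_{\ell^1}=1$ and $\|e^{-t\Delta_p}f\|_{\ell^\infty}\ge c\,t^{-\alpha/\theta}$.
\end{theo}

\begin{proof}
We follow the classical route through a Nash inequality. Let $g\neq0$ be finitely supported, and let $n$ be minimal with $N^n\ge2|\supp g|$. Then $0$ is a median of $g$ on every $n$-cell, so Theorem~\ref{thm:main}.(3) gives $\|g\|_{\ell^p}^p\le C|\supp g|^{\beta/\alpha}\Efun(g)$. By H\"older's inequality,
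\[
\|g\|_{\ell^2}^p\le C|\supp g|^{\frac p2-1+\frac\beta\alpha}\Efun(g).
\]
Let $v\ge0$ be finitely supported, with $\|v\|_{\ell^1}\le M$ and $Y:=\|v\|_{\ell^2}^2>0$. The function $g:=(v-\frac Y{4M})_+$ satisfies $\|g\|_{\ell^2}^2\ge Y/2$, $|\supp g|\le4M^2/Y$ and $\Efun(g)\le\Efun(v)$. Hence
\[
\Efun(v)\ge c\,Y^{1+\theta/\alpha}M^{-(\theta+\beta)/\alpha}.
\]
In view of~\eqref{eq:dissip}, the functions $v=(\varphi-k)_+$ therefore satisfy
\begin{equation}\label{eq:12}
\|v(t+s)\|_{\ell^2}^2\le Cs^{-\alpha/\theta}\|v(t)\|_{\ell^1}^{1+\beta/\theta},\qquad t\ge0,\ s>0.
\end{equation}

Fix $t,K>0$. Put $k_j:=K(1-2^{-j-1})$, $t_j:=t(1-2^{-j})$ and $M_j:=\|(\varphi(t_j)-k_j)_+\|_{\ell^1}$. With $b:=2^{1+\alpha/\theta}$, \eqref{eq:12} yields
\[
M_{j+1}\le\frac{\|(\varphi(t_{j+1})-k_j)_+\|_{\ell^2}^2}{k_{j+1}-k_j}\le C_0\,b^jK^{-1}t^{-\alpha/\theta}M_j^{1+\beta/\theta}.
\]
Choose $K:=C_0b^{\theta/\beta}t^{-\alpha/\theta}\|f\|_{\ell^1}^{\beta/\theta}$, assuming $f\ne0$. By induction $M_j\le b^{-j\theta/\beta}\|f\|_{\ell^1}$, and so $\varphi(t)\le K$. The same argument applies to $-\varphi$.

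For the lower bound let $r\ge1$, let $\psi$ be the cutoff function for a ball of radius $r$, and put $f:=\psi/\|\psi\|_{\ell^1}$. Then $\|f\|_{\ell^2}^2\ge cr^{-\alpha}$ and $\Efun(f)\le Cr^{\alpha-\beta-\alpha p}=Cr^{-\alpha-\theta}$. Along the flow, $\frac d{dt}\|\varphi\|_{\ell^2}^2=-2\Efun(\varphi)$ and $\Efun(\varphi)$ does not increase. Since $\|\varphi(t)\|_{\ell^1}\le1$,
\[
\|\varphi(t)\|_{\ell^\infty}\ge\|\varphi(t)\|_{\ell^2}^2\ge r^{-\alpha}\big(c-Ctr^{-\theta}\big).
\]
It suffices to take for $r$ a large multiple of $t^{1/\theta}$.
\end{proof}

\section{Appendix: Three facts from nonlinear potential theory}

The following statements are standard, cf.~\cite{HolSoa97}. They rest on the summation by parts formula
\begin{equation}\label{eq:parts}
\sum_{x\in\mV}\Delta_pu(x)\,\phi(x)=\sum_{\me}a(\me)|\nabla u(\me)|^{p-2}\nabla u(\me)\nabla\phi(\me),
\end{equation}
valid for finitely supported $\phi$. We have also used that $(u-k)_+$ is subharmonic wherever $u$ is, which is immediate from~\eqref{eq:plap}.

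\begin{lemma}\label{lem:app}
The following assertions hold.
\begin{enumerate}[(1)]
\item If $u\ge0$ is superharmonic at $x$, then $u(y)\le Cu(x)$ for all $y\sim x$.
\item Let $v$ be subharmonic in a finite set $U$. If $w\le v$ and $w=v$ off $U$, then
\[
\sum_{\me\cap U\ne\emptyset}a(\me)|\nabla v(\me)|^p\le\sum_{\me\cap U\ne\emptyset}a(\me)|\nabla w(\me)|^p .
\]
\item Let $\psi:\mV\to[0,1]$ be finitely supported. If $u$ is superharmonic in $\supp\psi$, and positive on this set and on its neighbors, then $\Efun_{\{\psi=1\}}(\log u)\le C\Efun(\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By~\eqref{eq:plap},
\[
a(x,y)(u(y)-u(x))_+^{p-1}\le\sum_{z\sim x}a(x,z)(u(x)-u(z))_+^{p-1}\le2d\Lambda\,u(x)^{p-1}.
\]

(2) By convexity and~\eqref{eq:parts}, the right-hand side exceeds the left-hand side by at least $p\sum_x\Delta_pv(x)(w-v)(x)\ge0$.

(3) Take $\phi:=\psi^pu^{1-p}$ in~\eqref{eq:parts}; the sum is then nonnegative. Consider an edge $\me=\{x,y\}$ that meets $\supp\psi$, with $q:=u(y)/u(x)<1$. Its contribution is
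\[
a(\me)(1-q)^{p-1}\big(\psi(x)^p-q^{1-p}\psi(y)^p\big).
\]
By convexity, $\psi(x)^p\le q^{(1-p)/2}\psi(y)^p+(1-q^{1/2})^{1-p}|\nabla\psi(\me)|^p$. So the contribution is at most
\[
a(\me)\Big(2^{p-1}|\nabla\psi(\me)|^p-\psi(y)^p(q^{-1}-1)^{p-1}\big(1-q^{(p-1)/2}\big)\Big).
\]
The quotient of $(q^{-1}-1)^{p-1}(1-q^{(p-1)/2})$ by $|\log q|^p$ is continuous and positive on $(0,1)$. It tends to $\infty$ as $q\to0$ and to $(p-1)/2$ as $q\to1$, so it is bounded away from zero. Summing over the edges completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AndTed20}
D.~Andreucci and A.~F. Tedeev.
Asymptotic estimates for the $p$-Laplacian on infinite graphs with decaying initial data.
\emph{Potential Anal.}, 53:677--699, 2020.

\bibitem{BarBas89}
M.~T. Barlow and R.~F. Bass.
The construction of Brownian motion on the Sierpi\'nski carpet.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 25:225--257, 1989.

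\bibitem{BarBas99a}
M.~T. Barlow and R.~F. Bass.
Brownian motion and harmonic analysis on Sierpinski carpets.
\emph{Canad. J. Math.}, 51:673--744, 1999.

\bibitem{BarBas99b}
M.~T. Barlow and R.~F. Bass.
Random walks on graphical Sierpinski carpets.
In \emph{Random Walks and Discrete Potential Theory (Cortona, 1997)}, pages 26--55. Cambridge Univ. Press, 1999.

\bibitem{BouKle13}
M.~Bourdon and B.~Kleiner.
Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups.
\emph{Groups Geom. Dyn.}, 7:39--107, 2013.

\bibitem{Eri26}
S.~Eriksson-Bique.
On the resistance conjecture.
arXiv:2602.05477, 2026.

\bibitem{HolSoa97}
I.~Holopainen and P.~M. Soardi.
A strong Liouville theorem for $p$-harmonic functions on graphs.
\emph{Ann. Acad. Sci. Fenn. Math.}, 22:205--226, 1997.

\bibitem{HuaMug15}
B.~Hua and D.~Mugnolo.
Time regularity and long-time behavior of parabolic $p$-Laplace equations on infinite graphs.
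\emph{J. Differential Equations}, 259:6162--6190, 2015.

\bibitem{Kig23}
J.~Kigami.
\emph{Conductive Homogeneity of Compact Metric Spaces and Construction of $p$-Energy}.
Mem. Eur. Math. Soc. 5. EMS Press, 2023.

\bibitem{KusZho92}
S.~Kusuoka and X.~Y. Zhou.
Dirichlet forms on fractals: Poincar\'e constant and resistance.
\emph{Probab. Theory Related Fields}, 93:169--196, 1992.

\bibitem{Mug13}
D.~Mugnolo.
Parabolic theory of the discrete $p$-Laplace operator.
\emph{Nonlinear Anal.}, 87:33--60, 2013.

\bibitem{MurShi25}
M.~Murugan and R.~Shimizu.
First-order Sobolev spaces, self-similar energies and energy measures on the Sierpi\'nski carpet.
\emph{Comm. Pure Appl. Math.}, 78, 2025.

\bibitem{NakYam76}
T.~Nakamura and M.~Yamasaki.
Generalized extremal length of an infinite network.
\emph{Hiroshima Math. J.}, 6:95--111, 1976.

\bibitem{Shi24}
R.~Shimizu.
Construction of $p$-energy and associated energy measures on Sierpi\'nski carpets.
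\emph{Trans. Amer. Math. Soc.}, 377:951--1032, 2024.

\bibitem{SurZha26}
P.~S\"urig and X.~Zhao.
Leibenson's equation on graphs.
arXiv:2608.15168, 2026.

\bibitem{Yan25}
M.~Yang.
$p$-Poincar\'e inequalities and cutoff Sobolev inequalities on metric measure spaces.
arXiv:2504.09503, 2025.

\end{thebibliography}

\end{document}
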